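\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\def\inv{^{-1}}
\let\epsilon\varepsilon
\def\Hyp{\mathbb{H}}
\def\E{\mathbb{E}}
\def\O{\mathcal{O}}
\def\calL{\mathcal{L}}
\def\calT{\mathcal{T}}
\def\calE{\mathcal{E}}
\def\mk{\mathfrak{m}}
\def\df{\textsf{def}}

\title{Central trees and the simple lifting degree of random curves on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the least degree of a cover in which a random closed curve on a hyperbolic surface $S$ lifts to a simple curve. If the curve is given by $n$ steps of a finitely supported random walk with entropy $h$, this degree is asymptotic to $hn/(|\chi(S)|\log n)$. The result holds for closed surfaces and for surfaces with boundary, and it settles a problem raised by Gupta and Kapovich. The cover is obtained from a Stallings graph made entirely of central trees.
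\end{abstract}

%%%%%%%%%%%%%%%%%%
\section{Introduction}

The self-intersections of a primitive closed geodesic on a hyperbolic surface can always be removed by lifting it to a finite cover. This is a theorem of Scott \cite{Scott}, and the least degree of such a cover is called the \emph{simple lifting degree} of the geodesic.

The worst case is well understood. Patel \cite{Patel} bounded the simple lifting degree by a linear function of the length, and Gaster \cite{Gaster} gave curves which require a linear degree. These curves are very special, and they say little about what happens for a typical one.

Gupta and Kapovich \cite{GK} raised the problem of finding the asymptotic behavior of the degree along natural sequences of curves, such as random ones. For a non-backtracking random walk of length $n$, they obtained a lower bound of order $\log^{1/3}n$. Aougab and Gaster \cite{AG} then showed that, for a punctured surface and the simple random walk on a free basis of its fundamental group, the degree lies between the orders $n/\log n$ and $n$. To our knowledge, the order of magnitude has not been determined for any surface or any walk.

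We determine it, together with the leading constant. Let $S$ be a compact oriented surface with $\chi(S)<0$, possibly closed. Let $w_n$ be a random walk on $\pi_1(S)$ whose support is finite and generates the group as a semigroup, and let $h$ be its asymptotic entropy. Theorem~\ref{thm: main} states that the simple lifting degree of $w_n$ is asymptotic, in probability, to
$$\frac{h}{|\chi(S)|}\cdot\frac{n}{\log n}.$$
In the setting of Aougab and Gaster, with a free group of rank $r$, this is $\frac{\log(2r-1)}{r}\cdot\frac n{\log n}$.

The formula has a simple meaning. The walk is spread over about $e^{hn}$ elements, there are about $(d!)^{|\chi(S)|}$ covers of degree $d$, and each of them contains comparatively few simple curves. This gives the lower bound. Most of the work goes into showing that the bound is attained.

Our construction is reminiscent of the \emph{central tree property}, as used by Roy, Ventura and Weil \cite{RVW}. If the words of a tuple and their inverses have distinct short prefixes, then all the folding takes place in a small tree, and the Stallings graph can be written down in advance: it consists of this tree and of disjoint paths joining its leaves. We cut a single random element into blocks of logarithmic length, and we collect blocks which agree in the middle and are told apart near both ends. Each collection folds into a tree, with one strand at each leaf. The trees are then joined leaf to leaf, and no further folding occurs. They can be chosen so that the strands do not cross and so that almost all vertices have full degree. The first condition makes the curve simple, and the second yields the exact constant.

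Several ideas are borrowed. Matching factors of logarithmic length in a random word is the method of Calegari and Walker \cite{CW} for stable commutator length. The switching argument in Section~\ref{sec: marks} is modeled on the pivotal times of Gou\"ezel \cite{Gouezel}, and simple arcs are counted as in Birman and Series \cite{BS}. For closed surfaces, we rely on a theorem of Lazarovich, Levit and Minsky \cite{LLM}.

Section~\ref{sec: prelim} collects what we need about covers, Stallings graphs and random walks. The trees are described in Section~\ref{sec: trees}, and Section~\ref{sec: marks} locates the places where a random walk can be cut. The two bounds are proved in Section~\ref{sec: degree}.

%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec: prelim}

Logarithms are natural. The letters $C$ and $c$ denote positive constants which may change from line to line. They never depend on $n$, nor on the parameters $t$ and $T$ of Section~\ref{sec: trees}.

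\subsection{Surfaces and their covers}

We fix a compact connected oriented surface $S$ with $\chi(S)<0$, and a hyperbolic metric on it with geodesic, possibly empty, boundary. Our problem is topological, so punctures are treated as boundary components. The group $\Gamma=\pi_1(S)$ acts freely and discretely on the hyperbolic plane $\Hyp$, without parabolic elements.

For $g\ne1$ in $\Gamma$, let $\deg(g)$ be the least index of a subgroup $\Gamma'\ni g$ such that $g$ is represented by a simple closed curve in $\Hyp/\Gamma'$. We put $\deg(g)=\infty$ if there is no such subgroup or if $g=1$. One may also allow the simple curve to cover $g$ several times, which leads to $\deg^*(g)=\min_{j\ge1}\deg(g^j)$. Both numbers are invariant under conjugation, and $\deg^*\le\deg$.

\begin{fact}\label{fact: subgroups}
$\Gamma$ has at most $d\,2^d\,(d!)^{|\chi(S)|}$ subgroups of index $d$.
\end{fact}

\begin{proof}
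Their number is at most $|\mathrm{Hom}(\Gamma,\mathrm{Sym}(d))|/(d-1)!$. If $\Gamma$ is free, there are $(d!)^{|\chi(S)|+1}$ homomorphisms. If $S$ is closed, the Frobenius formula multiplies this number by $\sum_\pi(\dim\pi)^{\chi(S)}$, where $\pi$ runs over the irreducible representations of $\mathrm{Sym}(d)$. There are at most $2^d$ of those.
\end{proof}

We will use the following quantitative form of Scott's theorem.

\begin{theorem}[Lazarovich, Levit, Minsky \cite{LLM}]\label{thm: LLM}
If $S$ is closed, there is a constant $\kappa$ with the following property. Every compact subsurface $Y$ with geodesic boundary of a cover of $S$ embeds, compatibly with the projections to $S$, in a finite cover of $S$ with area at most $\mathrm{area}(Y)+\kappa\,\mathrm{length}(\partial Y)$.
\end{theorem}

\subsection{Stallings graphs with stretched edges}\label{sec: graphs}

Half-planes are closed, and $P^*$ is the half-plane opposite to $P$. Let $A\subset\Gamma$ have $r\ge2$ elements, and let $\tilde A=A\cup A\inv$. We call $F=\langle A\rangle$ a \emph{Schottky subgroup} if it comes with $2r$ half-planes $P_x$ ($x\in\tilde A$), with disjoint closures in $\Hyp\cup\partial\Hyp$, such that $xP_{x\inv}^*=P_x$. A reduced word with first letter $x$ and last letter $y$ then maps $P_{y\inv}^*$ into $P_x$, and $F$ is free on $A$. The fundamental group of a compact hyperbolic surface with non-empty geodesic boundary has such a structure: cut the surface into a disc along arcs orthogonal to the boundary, and prolong their lifts.

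Let $D=\bigcap_xP_x^*$. We fix a point $o$ in the interior of $D$ and two distinct letters $a,b\in A$, and we put $\|g\|=1+\mathrm{dist}(o,go)$. A ball of radius $s$ in $\Hyp$ contains at most $Ce^s$ points of $\Gamma o$.

An element $y\in\Gamma$ is a \emph{link} if $yP_{a\inv}^*\subseteq P_a$. Thus a link behaves like a reduced word which starts and ends with $a$, but it need not lie in $F$.

A \emph{stretched graph} is a finite connected graph $G$ with edges labeled by $A$, folded in the sense of Stallings \cite{Stallings}, in which some of the $a$-labeled edges are assigned a link. These edges are said to be \emph{stretched}. The \emph{value} of an edge is its link if it has one, and its label otherwise. The value of a path is the corresponding product in $\Gamma$. A \emph{free slot} is a pair $(v,x)$, with $v$ a vertex and $x\in\tilde A$, such that $x$ cannot be read from $v$. The \emph{defect} $\df(G)$ is the number of free slots, plus the sum of $\|y\|$ over the links $y$ of the stretched edges. If $V$ is the vertex set, counting half-edges gives
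\begin{equation}\label{eq: vertices}
(r-1)|V|\le|\chi(G)|+\df(G).
\end{equation}

The half-planes $P_x$ are cyclically ordered around $D$. This orders the half-edges at each vertex of $G$, and so determines a compact oriented surface, the \emph{thickening} of $G$. A closed path is \emph{simple} if it is homotopic, in the thickening, to a non-contractible simple closed curve.

\begin{lemma}\label{lm: thickening}
The value map is an isomorphism from $\pi_1(G)$ to a subgroup $H$ of $\Gamma$. It is induced by a homeomorphism from the interior of the thickening of $G$ to $\Hyp/H$.
\end{lemma}

\begin{proof}
Take a copy of $D$ for each vertex. For an unstretched edge labeled $x$, glue the side $\partial P_x$ at its origin to the side $\partial P_{x\inv}$ at its end, by means of $x$. For an edge with link $y$, insert the strip $P_a\cap yP_{a\inv}$ between the two sides. At each free slot $(v,x)$, attach $P_x$. The result is a hyperbolic surface, homeomorphic to the interior of the thickening, whose holonomy is the value map. Distinct sides of $D$ are at positive distance, so a path of finite length in the universal cover meets finitely many pieces. The surface is therefore complete, and the statement follows.
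\end{proof}

\begin{proposition}\label{prop: completion}
Let $\Gamma_0$ have finite index in $\Gamma$ and let $\epsilon>0$. There are a Schottky subgroup $F\le\Gamma_0$ and a constant $C_0\ge1$ with the following properties.
\begin{enumerate}
\item[(i)] If $G$ is a stretched graph with $\chi(G)<0$ and $g$ is the value of a simple closed path in $G$, then
$$\deg(g)\le(1+\epsilon)\frac{|\chi(G)|}{|\chi(S)|}+C_0\,\df(G).$$
\item[(ii)] There is a countable $\Gamma$-invariant family of disjoint geodesics, called \emph{walls}, two of which bound half-planes $U^-\subseteq P_{a\inv}$ and $U^+\subseteq P_a$. Each of $U^-$ and $U^+$ contains points of $\Gamma_0o$ arbitrarily far from its boundary.
\end{enumerate}
\end{proposition}

\begin{proof}
In (i), let $H$ be as in Lemma~\ref{lm: thickening}, so that $g$ is represented by a simple closed curve in $\Hyp/H$.

Suppose first that $S$ has boundary. Cut $S$ into a disc as above. This gives a basis $B$ of $\Gamma$ and a tiling of $\Hyp$, whose sides we take as walls. Let $F=\Gamma_0$, of index $q$, and choose a spanning tree of its Schreier graph over $B$. Let $A$ be the associated basis, and let $D$ be the union of the $q$ tiles along the tree. Then (ii) holds with $U^\pm=P_{a^{\pm1}}$.

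Replace each vertex of $G$ with a copy of the spanning tree, each unstretched edge with the corresponding edge of the Schreier graph, and each stretched edge with a path spelling its link $y$ over $B$. Such a path has length at most $C\|y\|$. After folding, we get a graph over $B$ with fundamental group $H$ and at most $q|V|+C\,\df(G)$ vertices. Its thickening is a compact core of $\Hyp/H$, so it contains a simple curve representing $g$. Adding edges, but no vertices, turns this graph into the Schreier graph of a finite index subgroup, and the thickening embeds in the corresponding cover. Since $r-1=q|\chi(S)|$, Statement~(i) follows from \eqref{eq: vertices}.

Now suppose that $S$ is closed. Cut $\Hyp/\Gamma_0$ along a non-separating simple closed geodesic, and glue copies of the result in a chain $\Sigma$. The length of $\partial\Sigma$ does not depend on the number of copies, so we may arrange that $\kappa\,\mathrm{length}(\partial\Sigma)\le2\pi\epsilon|\chi(\Sigma)|$. Let $F=\pi_1(\Sigma)$, so that $r-1=|\chi(\Sigma)|$. As walls, take the lifts of a simple closed geodesic of $S$. Large positive and negative powers of $a$ move any wall other than the axis of $a$ into $P_a$ and $P_{a\inv}$. Since $\Gamma_0$ is cocompact, this gives (ii).

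Let $Y$ be the convex core of $\Hyp/H$. It has area $2\pi|\chi(G)|$, and its boundary geodesics are homotopic to the boundary cycles of the thickening of $G$. Cut these cycles at every corner which contains a free slot or touches a stretched edge. There are at most $4\,\df(G)$ such corners. Each resulting piece is either a stretched edge, or a path whose label follows a boundary word $z$ of $\Sigma$. A piece of the second kind which goes $j$ full times around $z$ moves $o$ by at most $j$ times the translation length of $z$, plus $C$. A cycle with no cut covers a component of $\partial\Sigma$.

Each oriented edge of $G$ occurs once in the boundary cycles, and each letter labels at most $|V|$ oriented edges. So there are at most $|V|$ full turns around each boundary word, and
$$\mathrm{length}(\partial Y)\le|V|\,\mathrm{length}(\partial\Sigma)+C\,\df(G).$$
By \eqref{eq: vertices} and Theorem~\ref{thm: LLM}, $Y$ embeds in a cover of area at most $2\pi(1+\epsilon)|\chi(G)|+C\,\df(G)$. Dividing by the area $2\pi|\chi(S)|$ of $S$ gives (i).
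\end{proof}

We always choose $o$ outside the walls.

\subsection{Random walks}\label{sec: walks}

Let $\mu$ be a probability measure on $\Gamma$ whose support is finite and generates $\Gamma$ as a semigroup. Let $w_n$ be the product of $n$ independent \emph{increments} with law $\mu$. The asymptotic entropy is $h=\lim\frac1n\mathrm{Ent}(\mu^{*n})$, where $\mathrm{Ent}$ is the Shannon entropy. It is positive since $\Gamma$ is not amenable. By \cite{Derriennic,KV}, $-\frac1n\log\mu^{*n}(w_n)$ tends almost surely to $h$. This has the following consequence.

\begin{fact}\label{fact: Shannon}
If $\epsilon>0$ and the sets $X_n\subseteq\Gamma$ satisfy $|X_n|\le e^{(h-\epsilon)n+o(n)}$, then the probability that $w_n\in X_n$ tends to $0$.
\end{fact}

To deal with periodic walks, choose $m_0\ge1$ with $\mu^{*m_0}(1)>0$, and let $\Gamma_0$ be the increasing union of the supports of the $\mu^{*jm_0}$. It is closed under products and contains all $m_0$-th powers, so it is a subgroup. If $\mu(g)>0$, then $\Gamma=\bigcup_{0\le j<m_0}\Gamma_0g^{-j}$, so $\Gamma_0$ has finite index. Every finite subset of $\Gamma_0$ lies in the support of a single $\mu^{*m}$.

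\begin{lemma}\label{lm: crossing}
For every geodesic $\Lambda$ of $\Hyp$ and every $s\ge0$, the probability that the segment $[w_uo,w_{u+1}o]$ meets $\Lambda$ for some $u\ge s$ is at most $Ce^{-cs}$. The same holds for the walk with inverted increments.
\end{lemma}

\begin{proof}
The support of $\mu^{*m_0}$ contains $1$ and generates a non-amenable group, so convolution by this measure has norm less than $1$ on $\ell^2$ \cite{Day}. Hence $\mu^{*u}(g)\le Ce^{-cu}$ for all $g$. If the segment meets $\Lambda$, then $w_uo$ is within distance $C$ of $\Lambda$ and within distance $Cu$ of $o$. There are at most $C(u+1)$ such orbit points. It remains to sum over $u\ge s$.
\end{proof}

%%%%%%%%%%%%%%%%%%
\section{Central trees: carrying many strands without crossings}\label{sec: trees}

Let $t\ge2$ be even. Let $\calL$ be the set of reduced words of length $t$ which do not start with $a\inv$, with the word $a^t$ removed. Then $|\calL|=(2r-1)^t-1$, and \emph{every letter ends the same number of words of $\calL$}. Indeed, the transition matrix of reduced words is $J-\iota$, where $J$ has all entries equal to $1$ and $\iota$ is the matrix of $x\mapsto x\inv$. Its $t$-th power is the identity plus a multiple of $J$. We write $\calL'$ for the set of mirror images of the words of $\calL$.

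Let $T\ge1$. A \emph{shape} is a tuple of links $(y_1,\dots,y_T,y_0,y_T',\dots,y_1')$. A \emph{block} of this shape is an expression
\begin{equation}\label{eq: block}
\underbrace{z'\,y_1\,b^{\pm1}\cdots y_T\,b^{\pm1}}_{\text{left part}}\ y_0\ \underbrace{b^{\pm1}\,y_T'\cdots b^{\pm1}\,y_1'\,z}_{\text{right part}},\qquad z'\in\calL',\ z\in\calL,
\end{equation}
with arbitrary signs. We view it as a path in which each link occupies a stretched $a$-edge, and the label of this path is reduced. There are $K=2^T|\calL|$ left parts and as many right parts. A \emph{full family} consists of the $K^2$ blocks of one shape. The \emph{weight} of the shape is
$$\omega=\sum_{i=1}^T2^{-i}\big(\|y_i\|+\|y_i'\|\big).$$

We say that a set of blocks is \emph{carried} by a stretched tree if the blocks label paths between its leaves, these paths cover the tree, each leaf is used exactly once, and the paths can be drawn as disjoint arcs in the thickening. Free slots at the leaves are not counted in the defect of such a tree.

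\begin{proposition}\label{prop: trees}
A full family can be partitioned into $2K-1$ sets, each carried by a tree, in such a way that the total defect of these trees is at most
$$K^2\cdot C\left(\frac{\omega}{|\calL|}+\frac{\|y_0\|+t+T}{K}\right).$$
\end{proposition}

\begin{proof}
Start with a central edge, with link $y_0$. Attach the tree of prefixes of the right parts at its end, and the tree of suffixes of the left parts at its origin. The resulting tree $\calT$ is folded, and its thickening is a disc. The central edge separates the left leaves from the right ones, so we can number the leaves in the cyclic order $\lambda_1,\dots,\lambda_K,\rho_K,\dots,\rho_1$. The blocks are the paths from $\lambda_i$ to $\rho_j$.

For $|s|<K$, let $\calT_s$ be the union of the blocks with $j-i=s$. Their pairs of endpoints are nested on the boundary of the disc, so these blocks are carried by $\calT_s$.

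In $\calT$, each of $y_i$ and $y_i'$ occurs $2^{T-i+1}$ times. The free slots of $\calT$ are at the endpoints of stretched edges, except for one slot in each of the $2^{T+1}$ outer trees, where $a^t$ was removed. Hence $\df(\calT)\le C(\|y_0\|+2^T\omega)$.

On each side of the central edge, the leaves of $\calT_s$ form an interval, and so do the leaves of $\calT$ beyond any given vertex. It follows that a vertex which has more free slots in $\calT_s$ than in $\calT$ lies on the first or on the last block of $\calT_s$. Therefore $\df(\calT_s)\le\df(\calT)+C(t+T)$. Summing over $s$ and using $2^T=K/|\calL|$ gives the result.
\end{proof}

The two kinds of branching have different purposes. The letters $b^{\pm1}$ let many blocks share the long link $y_0$. The outer trees make the cost of the remaining links small.

%%%%%%%%%%%%%%%%%%
\section{Marks: where a random walk can be cut}\label{sec: marks}

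Let $F$ and $U^\pm$ be given by Proposition~\ref{prop: completion}, for the subgroup $\Gamma_0$ of Section~\ref{sec: walks}. The walk needs many increments to reach a distant geodesic. By Lemma~\ref{lm: crossing}, we can therefore choose $\beta\in\Gamma_0$ such that, with probability at least $1/2$, all the points $w_uo$ ($u\ge0$) lie in $\beta\inv U^+$. Similarly, we choose $\alpha\in\Gamma_0$ such that the walk with inverted increments stays in $\alpha U^-$ with probability at least $1/2$.

Fix $m$ such that the support of $\nu=\mu^{*m}$ contains $\tilde A$, $\alpha$ and $\beta$. We regard these elements as $2r+2$ distinct \emph{special symbols}, and we add an \emph{ordinary symbol} for each element of $\Gamma$. For a small fixed $p>0$, the law $\nu$ is that of the value of a random symbol which equals each special symbol with probability exactly $p$.

Let $N=\lfloor n/m\rfloor+1$. Group the increments of $w_n$ into $N-1$ \emph{steps} of $m$ increments, each represented by a random symbol as above, and a last, shorter step, represented by an ordinary symbol. Extend the sequence of steps periodically to $\mathbb Z$. Let $W_0=1$, let $W_i$ be $W_{i-1}$ times the value of step $i$, and put $o_i=W_io$. Thus $W_N=w_n$. Finally, let $k=\lfloor N/10\rfloor$. We assume that $n$ is large compared with $t$.

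The \emph{short variants} are $b$ and $b\inv$. The \emph{long variants} are the words of length $2t-1$ with a prefix in $\calL$ and a suffix in $\calL'$. If a long variant is chosen uniformly, then this prefix and this suffix are each uniformly distributed, by the first paragraph of Section~\ref{sec: trees}.

A short (resp., long) \emph{mark} is an interval $\mk=(i,j]$ of steps whose symbols are special and spell $\alpha v\beta$, where $v$ is a short (resp., long) variant. Distinct marks are disjoint. We associate with $\mk$ the half-planes
$$E^-(\mk)=W_{i+1}U^-\qquad\text{and}\qquad E^+(\mk)=W_{j-1}U^+,$$
which are bounded by walls and contain $o_i$ and $o_j$, respectively. The word $v$ is reduced and neither starts nor ends with $a\inv$. It follows that these half-planes are disjoint, and that the points $o_s$ with $i<s<j$ lie in neither of them.

The mark is \emph{$u$-good} if $o_s\in E^-(\mk)$ for $i-u\le s\le i$, and $o_s\in E^+(\mk)$ for $j\le s\le j+u$. It is \emph{good} if it is $k$-good. This condition does not involve the variant of $\mk$.

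\begin{lemma}\label{lm: link}
If $\mk=(i,j]$ and $\mk'=(i',j']$ are good marks with $0\le i'-j<k$, then the element $W_{j-1}\inv W_{i'+1}$, which separates their variants, is a link.
\end{lemma}

\begin{proof}
Let $X=E^+(\mk)$ and $X'=E^-(\mk')$. Then $o_j\in X\cap X'$, $o_{j-1}\in X'\setminus X$ and $o_{i'+1}\in X\setminus X'$. Since walls do not cross, this forces $(X')^*\subseteq X$. So the element in question maps $(U^-)^*$ into $U^+$, and hence $P_{a\inv}^*$ into $P_a$.
\end{proof}

The \emph{skeleton} of the walk is the sequence of its symbols, in which the letters of the variants of the good marks are replaced with blanks.

\begin{lemma}\label{lm: switching}
Given the skeleton, the variants of the good marks in one period are independent, and each is uniform among the variants of its length.
\end{lemma}

\begin{proof}
Change the variant of a good mark $\mk=(i,j]$, and of its periodic translates, to another variant of the same length. This preserves the probability of the sequence and the set of marks. It suffices to show that it also preserves the set of good marks.

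Consider a mark $\mk'=(i',j']$ with $j'\le i$, and the condition that $o_s\in E^+(\mk')$ for $j'\le s\le j'+k$. The condition is invariant under translation, so we may keep $W_i$ fixed. It is unaffected if $j'+k\le i$. Otherwise, both $o_{j'-1}$ and $o_{j'}$ lie in $E^-(\mk)$. The wall $\partial E^+(\mk')$ separates these points, so it lies inside $E^-(\mk)$, and $E^-(\mk)^*$ is entirely on one side of it. The only relevant points which may move are the $o_s$ with $i<s\le j'+k$, and they lie in $E^-(\mk)^*$ whatever the variant. Thus the condition is again unaffected. The argument for marks to the right of $\mk$ is symmetric.
\end{proof}

\begin{lemma}\label{lm: gaps}
A given interval of $x\le k$ steps contains no good short mark with probability at most $Ce^{-c\sqrt x}$. It contains no good long mark with probability at most $C\exp(-cp^{2t}\sqrt x)$.
\end{lemma}

\begin{proof}
Let $u=\lfloor\sqrt x\rfloor$, and let $f$ be the length of the marks considered, that is, $3$ or $2t+1$. We may assume that $u\ge f$, since the bounds are otherwise trivial. The interval contains at least $u/3-2$ disjoint intervals of length $2u+f$ which avoid the steps of index $0$ modulo $N$. Independently, each of them has a $u$-good mark at its center with probability at least $p^f/4$. By Lemma~\ref{lm: crossing}, the probability that one of these centers is a $u$-good mark but not a good mark is at most $Cue^{-cu}$. The two bounds follow.
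\end{proof}

%%%%%%%%%%%%%%%%%%
\section{The simple lifting degree of a random curve}\label{sec: degree}

\subsection{Counting covers}

\begin{proposition}\label{prop: lower}
Let $0<\epsilon<h$ and $d=\big\lfloor\frac{h-\epsilon}{|\chi(S)|}\cdot\frac n{\log n}\big\rfloor$. The probability that $\deg^*(w_n)\le d$ tends to $0$.
\end{proposition}

\begin{proof}
We first count the conjugacy classes with translation length $\O(n)$ and $\deg^*\le d$. Each is a power, with exponent $\O(n)$, of a primitive closed geodesic $\gamma$. We may ignore the finitely many boundary geodesics. Fix a geodesic triangulation of $S$ whose vertices avoid all the other closed geodesics.

In some cover of degree at most $d$, there is a simple closed geodesic above $\gamma$. Follow it for the length of $\gamma$, starting on an edge of the lifted triangulation. This gives a simple arc, made of $\O(n)$ chords in $\O(d)$ triangles. Record how many chords cut off each corner of each triangle, and which chord ends are the start and the end of the arc. All other chord ends are matched in order along the edges, so these data determine the sequence of edges crossed, and hence $\gamma$. The number of possible data is at most $Cn^2\binom{Cn+Cd}{Cd}=e^{o(n)}$, since $d=o(n)$. By Fact~\ref{fact: subgroups}, there are at most
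$$(d!)^{|\chi(S)|}\,e^{o(n)}\le e^{(h-\epsilon)n+o(n)}$$
classes.

Next we locate the axis of $w_n$. By Lemma~\ref{lm: gaps}, with probability tending to $1$, every interval of $\lceil\log^3n\rceil$ steps contains a good short mark. By Lemma~\ref{lm: link}, $w_n$ is then conjugate, by an element of norm $\O(\log^3n)$, to a product $g=v_1y_1\cdots v_jy_j$ of short variants and links. This element maps $P_{a\inv}^*$ into $P_{v_1}$, so its axis runs from $P_{a\inv}$ to $P_{v_1}$ and passes within bounded distance of $o$. In particular, the axis of $w_n$ passes within distance $\sqrt n$ of $o$.

A class with translation length $\O(n)$ has $\O(ne^{\sqrt n})$ elements with this last property, since they correspond to orbit points near a fundamental segment of one axis. Fact~\ref{fact: Shannon} concludes the proof.
\end{proof}

\subsection{Building a cover}

Fix $0<\epsilon<1$, and use it in the choice of $F$ in Section~\ref{sec: marks}. Choose $q$ such that $\mathrm{Ent}(\nu^{*q})\le(h+\epsilon/2)mq$. Let $\ell$ be the largest multiple of $q$ with $(h+2\epsilon)m\ell\le\log n$, and put
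$$T=\lceil2\log_2\ell\rceil,\qquad R=\Big\lfloor\frac{N-1}{\ell}\Big\rfloor-1\ \sim\ (h+2\epsilon)\frac n{\log n}.$$
The parameter $t$ will be fixed later, independently of $n$. Note that $K\ge\ell^2$, and that $K=\O(\ell^2)$ for fixed $t$.

An index $1\le j\le R$ is \emph{regular} if $(j\ell,j\ell+\sqrt\ell\,]$ contains a good long mark, and every interval of $\lceil\ell^{1/4}\rceil$ steps within distance $\ell$ of $j\ell$ contains a good short mark. By Lemma~\ref{lm: gaps}, an index is irregular with probability $o(1/\ell)$. So the event $\Omega$ that at most $R/100$ indices are irregular has probability tending to $1$. On $\Omega$, we proceed as follows.

\paragraph{Construction of the graph $G$}
\begin{enumerate}
\item[(1)] For each regular $j$, call the first good long mark after $j\ell$ a \emph{cut}. Cyclically consecutive cuts are less than $k$ steps apart. By Lemma~\ref{lm: link}, the part of the walk between their middle letters, both included, has the form $z'yz$ with $z'\in\calL'$, $z\in\calL$ and $y$ a link. Call it a \emph{segment}.
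\item[(2)] If a segment joins the cuts of indices $j$ and $j+1$, select its first $T$ and its last $T$ good short marks. By Lemma~\ref{lm: link}, this writes the segment as a block \eqref{eq: block}.
\item[(3)] For each shape, form as many disjoint full families as possible, and take the trees given by Proposition~\ref{prop: trees}. Each remaining segment is \emph{left over}, and is carried by its own path.
\item[(4)] Each cut corresponds to two leaf edges with the same label: the last edge of one segment and the first edge of the next. Delete the two leaves and merge these two edges into one. Let $G$ be the resulting graph.
\end{enumerate}

Step~(4) does not change the labels around the remaining vertices. So $G$ is a stretched graph, and its defect is the sum of the defects of the trees. Its Euler characteristic is the number of trees minus the number of cuts, so $|\chi(G)|\le R$.

The segments form a cyclically reduced closed path in $G$, whose value is a conjugate of $w_n$. \emph{This path is simple.} Indeed, the thickening of $G$ is obtained by gluing discs along boundary intervals. The segments are disjoint arcs in these discs, and each interval contains exactly one of their endpoints.

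\begin{proposition}\label{prop: defect}
For fixed $t$, as $n$ tends to infinity,
$$\E\big[\df(G)\,1_\Omega\big]\le\Big(\frac{Ct^2}{|\calL|}+o(1)\Big)R.$$
\end{proposition}

\begin{proof}
We first show that most blocks have their shape in a short list. Let $\calE$ be the set of elements $g$ with $\nu^{*\ell}(g)\ge e^{-(h+\epsilon)m\ell}$, so that $|\calE|\le e^{(h+\epsilon)m\ell}$. Grouping the steps $q$ at a time bounds $-\log\nu^{*\ell}(W_\ell)$ above by a sum of $\ell/q$ independent bounded variables with mean $\mathrm{Ent}(\nu^{*q})$. By Hoeffding's inequality, the probability that $W_{j\ell}\inv W_{(j+1)\ell}\notin\calE$ is exponentially small in $\ell$.

In the block between regular indices $j$ and $j+1$, the links $y_i$ and $y_i'$ ($i\ge1$) have norm $\O(\ell^{1/4})$. The link $y_0$ is obtained from $W_{j\ell}\inv W_{(j+1)\ell}$ by multiplying it on both sides by elements of norm $\O(\sqrt\ell)$. If $W_{j\ell}\inv W_{(j+1)\ell}\in\calE$, the shape therefore belongs to a deterministic set $\Theta$ with
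$$|\Theta|\le|\calE|\,e^{\O(\sqrt\ell)}\le n^{1-\delta}$$
for some $\delta>0$ and all large $n$.

Next we bound the cost of the left over segments. The defect of each is at most $C$ times its number of steps. The segments which are not blocks with shape in $\Theta$ cover $\O(\ell)$ steps for each irregular index, for each index with $W_{j\ell}\inv W_{(j+1)\ell}\notin\calE$, and for the end of the period. Their expected total defect is thus $o(R)$.

Now condition on the skeleton, and on the variants of the good marks which are neither cuts nor selected in Step~(2). This determines whether $\Omega$ holds, as well as the shapes of all the blocks. Let $n_\theta$ be the number of blocks of shape $\theta$. By Lemma~\ref{lm: switching}, each of them is uniform among the $K^2$ blocks of that shape, and blocks which do not share a cut are independent. So the number $X_\xi$ of occurrences of a given block $\xi$ of shape $\theta$ has mean $n_\theta/K^2$ and variance at most $3n_\theta/K^2$. The number of left over blocks of shape $\theta$ is
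$$n_\theta-K^2\min_\xi X_\xi\ \le\ K^2\Big(\sum_\xi\big(X_\xi-n_\theta/K^2\big)^2\Big)^{1/2},$$
whose expectation is at most $K^2\sqrt{3n_\theta}$. By the Cauchy--Schwarz inequality, the left over blocks with shape in $\Theta$ have expected total defect at most $C\ell K^2\sqrt{|\Theta|R}=o(R)$.

It remains to consider the full families. By Proposition~\ref{prop: trees}, each of their blocks contributes at most $C\omega/|\calL|+o(1)$, since $\|y_0\|=\O(\ell)$ and $K\ge\ell^2$. We must bound the expected weight.

Fix $j$ and $1\le i\le T$. If $j$ is regular, consider its cut and the $i$ nearest good short marks on each side, and let $Z_i$ be the largest number of steps between two consecutive ones of these marks. If $j$ is irregular, let $Z_i=0$. Then $Z_i\le\ell$. Let $1\le u\le\ell$ and $x=\lceil u^2p^{-4t}\rceil$. If $Z_i>u$, then either $(j\ell,j\ell+x]$ contains no good long mark, or some interval of $u$ steps within distance $x+i(u+3)$ of $j\ell$ contains no good short mark. By Lemma~\ref{lm: gaps}, this has probability at most
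$$Ce^{-cu}+C\,i\,u^2p^{-4t}e^{-c\sqrt u}.$$
This is at most $Ce^{-c\sqrt u/2}$ as soon as $u$ exceeds a constant multiple of $(t+i)^2$. Hence $\E[Z_i]\le C(t+i)^2$. The two links $y_i$ and $y_i'$ on either side of the cut have norm at most $C(1+Z_i)$. So the sum of the weights of all the blocks has expectation at most $CR\sum_i2^{-i}(t+i)^2\le Ct^2R$, which completes the proof.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm: main}
Let $S$ be a compact connected oriented surface with $\chi(S)<0$. Let $\mu$ be a probability measure on $\pi_1(S)$ whose support is finite and generates $\pi_1(S)$ as a semigroup. Let $w_n$ be the associated random walk and $h$ its asymptotic entropy. Then
$$\frac{\log n}{n}\,\deg(w_n)\qquad\text{and}\qquad\frac{\log n}{n}\,\deg^*(w_n)$$
both converge in probability to $h/|\chi(S)|$.
\end{theorem}

\begin{proof}
In view of Proposition~\ref{prop: lower}, we only need an upper bound for $\deg(w_n)$. The constants $C$ in Proposition~\ref{prop: defect} and $C_0$ in Proposition~\ref{prop: completion} do not depend on $t$, while $|\calL|=(2r-1)^t-1$. Choose $t$ such that $C_0Ct^2/|\calL|\le\epsilon^2/2$. By Markov's inequality, for large $n$, with probability at least $1-\epsilon$, the event $\Omega$ holds and $C_0\,\df(G)\le\epsilon R$.

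In that case $\chi(G)<0$. Otherwise, $G$ would be a cycle with at least $R/2$ vertices, and its defect would be at least $R$. Proposition~\ref{prop: completion} now gives
$$\deg(w_n)\le\Big(\frac{1+\epsilon}{|\chi(S)|}+\epsilon\Big)R\ \sim\ \Big(\frac{1+\epsilon}{|\chi(S)|}+\epsilon\Big)(h+2\epsilon)\,\frac n{\log n}.$$
Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

The simple random walk on a free group of rank $r$ has entropy $\frac{r-1}{r}\log(2r-1)$. This gives an explicit answer in the case studied in \cite{AG}.

\begin{corollary}
Suppose that $\pi_1(S)$ is free of rank $r\ge2$, and let $w_n$ be the simple random walk on any of its bases. Then $\frac{\log n}n\deg(w_n)$ converges in probability to $\frac{\log(2r-1)}r$. In particular, the limit is the same for all surfaces with that fundamental group.
\end{corollary}

{\small
\begin{thebibliography}{99}

\bibitem{AG} T.~Aougab and J.~Gaster. Combinatorially random curves on surfaces. arXiv preprint, 2022.

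\bibitem{BS} J.~S. Birman and C.~Series. Geodesics with bounded intersection number on surfaces are sparsely distributed. \emph{Topology}, 24, 1985.

\bibitem{CW} D.~Calegari and A.~Walker. Random rigidity in the free group. \emph{Geom. Topol.}, 17, 2013.

\bibitem{Day} M.~M. Day. Convolutions, means, and spectra. \emph{Illinois J. Math.}, 8, 1964.

\bibitem{Derriennic} Y.~Derriennic. Quelques applications du th\'eor\`eme ergodique sous-additif. \emph{Ast\'erisque}, 74, 1980.

\bibitem{Gaster} J.~Gaster. Lifting curves simply. \emph{Int. Math. Res. Not.}, 2016.

\bibitem{Gouezel} S.~Gou\"ezel. Exponential bounds for random walks on hyperbolic spaces without moment conditions. \emph{Tunis. J. Math.}, 4, 2022.

\bibitem{GK} N.~Gupta and I.~Kapovich. The primitivity index function for a free group, and untangling closed curves on hyperbolic surfaces. With an appendix by K.~Bou-Rabee. \emph{Math. Proc. Cambridge Philos. Soc.}, 166, 2019. arXiv:1411.5523.

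\bibitem{KV} V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.}, 11, 1983.

\bibitem{LLM} N.~Lazarovich, A.~Levit and Y.~Minsky. Surface groups are flexibly stable. \emph{J. Eur. Math. Soc.}, 27, 2025.

\bibitem{Patel} P.~Patel. On a theorem of Peter Scott. \emph{Proc. Amer. Math. Soc.}, 142, 2014.

\bibitem{RVW} M.~Roy, E.~Ventura and P.~Weil. The central tree property and algorithmic problems on subgroups of free groups. \emph{J. Group Theory}, 27, 2024.

\bibitem{Scott} P.~Scott. Subgroups of surface groups are almost geometric. \emph{J. London Math. Soc. (2)}, 17, 1978.

\bibitem{Stallings} J.~R. Stallings. Topology of finite graphs. \emph{Invent. Math.}, 71, 1983.

\end{thebibliography}
}

\end{document}
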